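\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\RR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\eps}{\varepsilon}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}

\begin{document}

\title{Rectifiable fronts for all weak solutions\\ of the two-phase Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study arbitrary weak solutions of the two-phase Stefan problem
$u_t=\Delta\alpha(u)+f$ in any dimension, with mushy regions allowed. We prove that the
heat flux into the free boundary is concentrated on a countably rectifiable set. At almost
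every point for this flux, the solution has a unique blow-up, which is a planar front of
finite speed satisfying the Stefan condition. No flatness, monotonicity or nondegeneracy is
assumed. We also show that the free boundary may contain no open piece of a hypersurface,
and that for smooth data it may be singular during a whole interval of time.
\end{abstract}

\section{Introduction}

The subject of this paper is the free boundary in the two-phase Stefan problem
\begin{equation}\label{eq}
\partial_t u=\Delta\alpha(u)+f
\end{equation}
in an open set $\Omega\subset\R^n\times\R$, $n\ge1$. The function $\alpha$ vanishes on
$[-1,1]$ and is increasing and bi-Lipschitz on $(-\infty,-1]$ and on $[1,\infty)$, and
$f\in L^\infty_{loc}(\Omega)$. The model case is $\alpha(u)=(|u|-1)^+\sgn u$, $f=0$.

The classical form of the problem asks for a surface whose speed is given by the jump of the
heat flux across it. Equation \eqref{eq} can be solved for all time, but it makes no mention
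of a surface. We will prove that the surface is nevertheless always present, in the sense of
geometric measure theory, and that the classical condition holds on it pointwise.

For general solutions the known regularity concerns mainly the temperature. Caffarelli and
Evans \cite{CE}, DiBenedetto \cite{DiB}, Sacks \cite{S} and Ziemer \cite{Z} proved that
$\alpha(u)$ is continuous for bounded solutions of finite energy. Korten and Moore \cite{KM},
whose paper is our starting point, extended this to every $L^2_{loc}$ distributional solution
in the model case. They did so by showing that $\partial_t\alpha(u)\in L^2_{loc}$ and that
$|\alpha(u)|$ is subcaloric. Smoothness of the two-phase free boundary is known for Lipschitz or
flat free boundaries under nondegeneracy conditions (Athanasopoulos, Caffarelli and Salsa
\cite{ACS1,ACS2}) and near suitable Lipschitz initial data (Choi and Kim \cite{CK}). A recent
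account of the general case is given by Paiano and Velichkov \cite{PV}.

More is known with one phase. If there is no mushy region, the time integral of the temperature
solves an obstacle problem \cite{Du}, and one has the theory of Caffarelli \cite{C1} and of
Figalli, Ros-Oton and Serra \cite{FRS}. In a mushy region the right side of this obstacle problem
is only measurable and may vanish. Blank \cite{B} showed that blow-ups need not be unique even
when it is continuous and positive. The work closest to ours is that of Danielli and Korten
\cite{DaK}, which continues Korten's study of the structure of the free boundary measure for
$u_t=\Delta(u-1)^+$. They obtain the pointwise jump condition for this equation under an additional
hypothesis on the $n$-dimensional density of that measure. We treat both phases and need no such
hypothesis. The question has a well known counterpart for scalar conservation laws, namely whether
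the entropy dissipation is concentrated on shocks; see \cite{DOW}.

In \eqref{eq}, $u$ is the enthalpy, $f$ is a heat source, and
\[
\theta=\alpha(u),\qquad \chi=\max(-1,\min(u,1))
\]
are the temperature and the phase. Thus $u=\chi+b(\theta)$, with $b$ Lipschitz and $b(0)=0$.
The mushy region $\{|\chi|<1\}$ may be present initially, and a source can create it from smooth
data \cite{BMP}. By a \emph{weak solution} we mean a distributional solution
$u\in L^\infty_{loc}(\Omega)$ for which $\theta$ is continuous and $\nabla\theta\in L^2_{loc}$.
The continuity is automatic by \cite{DiB,S}. In the model case, \cite{KM} shows that every
$L^2_{loc}$ distributional solution is a weak solution.

Put $\theta^\pm=\max(\pm\theta,0)$. We will see that $\Delta\theta^\pm$ are Radon measures and that
\[
\mu_\pm=(\Delta\theta^\pm)\res\{\theta=0\}
\]
are nonnegative. The measure $\mu_+$ is the heat which the liquid delivers to the free boundary,
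and $\mu_-$ is the heat which the solid takes from it. In the model case
$\mu_\pm=(\Delta-\partial_t)\theta^\pm$. We call $\mu=\mu_++\mu_-$ the \emph{heat flux}.

We say that $z_0\in\Omega$ is a \emph{regular point} if there are a linear function
\[
\ell(y,s)=Vs-y\cdot\nu,\qquad |\nu|=1,\quad V\in\R,
\]
numbers $-1\le u_-<u_+\le1$, and numbers $a_\pm\ge0$ with $a_++a_->0$, such that as $r\to0$
\begin{equation}\label{reg}
u(z_0+r\,\cdot)\to u_+\one_{\{\ell>0\}}+u_-\one_{\{\ell<0\}},\qquad
\frac{\theta(z_0+r\,\cdot)}{r}\to a_+\ell^+-a_-\ell^-
\end{equation}
in $L^1_{loc}(\R^{n+1})$, and the spatial gradients in the second limit also converge in
$L^1_{loc}$. Necessarily $u_+=1$ if $a_+>0$, and $u_-=-1$ if $a_->0$. Passing to the limit in
\eqref{eq} shows that every regular point satisfies the Stefan condition
\begin{equation}\label{stefan}
(u_+-u_-)V=a_+-a_-.
\end{equation}
Let $\RR$ be the set of regular points, and write $A_t=\{x:(x,t)\in A\}$ for $A\subset\R^{n+1}$.
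A set is countably $k$-rectifiable if $\HH^k$-almost all of it is covered by countably many
$k$-dimensional $C^1$ submanifolds. Our main result is the following.

\begin{theorem}\label{main}
Let $u$ be any weak solution of \eqref{eq}. Then $\mu$-almost every point is regular. The set
$\RR$ is countably $n$-rectifiable, $\RR_t$ is countably $(n-1)$-rectifiable for a.e.\ $t$, and
\begin{gather}
\mu_\pm=\frac{a_\pm}{\sqrt{1+V^2}}\,\HH^n\res\RR=a_\pm\,(\HH^{n-1}\res\RR_t)\,dt,\label{flux}\\
\partial_t\chi=f\one_{\{\theta=0\}}\,dx\,dt+(u_+-u_-)V\,(\HH^{n-1}\res\RR_t)\,dt.\label{phase}
\end{gather}
\end{theorem}

In particular $\partial_tu$ has no Cantor part. Apart from the direct action of the source, all
change of phase takes place across rectifiable fronts. The theorem says nothing about the part of
the free boundary through which no heat flows. The next result shows that some restriction of this
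kind is necessary, and that ``rectifiable'' cannot be replaced by ``smooth on a relatively open
set''. Let $\Gamma_t=\partial\{x:\theta(x,t)\ne0\}$.

\begin{theorem}\label{ex}
Let $n\ge2$, and consider the Cauchy problem in the model case.
\begin{enumerate}
\item[(a)] There are bounded data and $t_0>0$ such that, for $0<t<t_0$, the set $\Gamma_t$ is
totally disconnected and has positive Lebesgue measure, while $\mu(\R^n\times I)>0$ for every open
interval $I\subset(0,t_0)$.
\item[(b)] There is a bounded $C^\infty$ initial temperature, whose gradient does not vanish on its
zero set, such that $\Gamma_t$ fails to be a $C^1$ hypersurface for every $t\in[\frac12,1]$.
\end{enumerate}
\end{theorem}

With one phase in $\R^3$, the free boundary is smooth at almost every time \cite{FRS}. By (b), this
does not extend to two phases. Persistent branching points in the presence of a mushy region are
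exhibited in \cite{PV}.

In Section 2 we prove an energy estimate and show that $\mu_+-\mu_-$ consists of jumps in time. This
lets us regard $\theta^+$, near a typical jump, as a one-phase solution whose latent heat is an
unknown measure. Section 3, which is the main step, treats this situation. Blow-ups are shown to be
flat, and the difficulty is to prevent the normal from rotating as in Blank's example. The rotation is
a singular integral taken over earlier times, and the ordering in time makes it antisymmetric up to
summable errors. Its convergence is then proved by adapting an idea of Mattila and Verdera \cite{MV}.
In Section 4 we prove Theorem~\ref{main}; at the points where $\mu_+$ and $\mu_-$ cancel we use a
theorem on harmonic measure of Azzam, Mourgoglou, Tolsa and Volberg \cite{AMTV}. Section 5 contains
the examples.

The operators $\nabla$, $D^2$ and $\Delta$ act in space only. We write $\avg_Aw$ for the mean of $w$
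on $A$, and $\pi_\#\sigma$ for the image of a measure $\sigma$ under $(x,t)\mapsto x$. The density of
a measure on $\R^n$ means the density of its absolutely continuous part. Constants $C$ may depend on
the solution and on the compact sets under consideration, but not on the scale.

\section{Energy estimates and the heat flux}

We first record some facts from potential theory. For more general results of the type (d), see
\cite{APR}.

\begin{lemma}\label{pot}
Let $w\ge0$ be continuous, and let $\Delta w$ be a signed Radon measure, in an open subset of $\R^n$
containing the closures of the balls below.
\begin{enumerate}
\item[(a)] If $\kappa\in\{1,2\}$ and $|\Delta w|(B_\rho(x))\le M\rho^{n-2+\kappa}$ for $\rho\le r$, then
$|\avg_{B_r(x)}w-w(x)|\le CMr^\kappa$.
\item[(b)] If $|\{w=0\}\cap B_R|\ge c|B_R|$ with $c>0$, then
$\|w\|_{L^1(B_R)}\le C(c,R)|\Delta w|(B_{4R})$.
\item[(c)] $\|\nabla w\|_{L^1(B_R)}\le C(R)\big(\|w\|_{L^1(B_{2R})}+|\Delta w|(B_{2R})\big)$. A family
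for which the right side is bounded is precompact in $W^{1,1}(B_R)$.
\item[(d)] The density of $\Delta w$ vanishes a.e.\ on $\{w=0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from
$\avg_{\partial B_r(x)}w-w(x)=c_n\int_0^r\rho^{1-n}\Delta w(B_\rho(x))\,d\rho$. Part (c) is standard.
For (b), let $m=|\Delta w|(B_{4R})$ and write $w=N+H$, where $N$ is the Newtonian potential of
$\Delta w\res B_{4R}$. Then $\|N\|_{L^1(B_{4R})}\le Cm$, and $H\ge-|N|$ is harmonic, so $H\ge-Cm$ in
$B_{3R}$. At some point of $\{w=0\}\cap B_R$ we have $H=-N\le Cm$. Harnack's inequality now bounds
$H$ in $B_R$.

For (d), let $x\in\{w=0\}$ be a point of density of this set such that
$|\Delta w-h\,dy|(B_r(x))=o(r^n)$ for some number $h$. By (a) and (c) the functions
$r^{-2}w(x+r\,\cdot)$ are precompact in $L^1_{loc}$. They tend to $0$ locally in measure and their
Laplacians tend to $h$. Hence $h=0$.
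\end{proof}

Parts (a) and (b) of the next theorem are close to the two main steps of \cite{KM}. Part (c) is
related to the nonincrease of the mushy region \cite{GZ}.

\begin{theorem}\label{energy}
Let $u$ be a weak solution, and let $Q=B\times J$ be an open cylinder with compact closure in $\Omega$.
\begin{enumerate}
\item[(a)] For small $\tau>0$,
\begin{equation}\label{incr}
\iint_Q\big(u(x,t+\tau)-u(x,t)\big)\big(\theta(x,t+\tau)-\theta(x,t)\big)\,dx\,dt\le C\tau^2 .
\end{equation}
Consequently $\partial_t\theta$ and $g=\partial_tb(\theta)-f$ belong to $L^2(Q)$.
\item[(b)] For a.e.\ $t\in J$ there are measures $\mu_\pm^t\ge0$ on $B$, carried by
$\{\theta(\cdot,t)=0\}$ and singular with respect to Lebesgue measure, such that
\begin{equation}\label{slice}
\Delta\theta^\pm(\cdot,t)=\mu^t_\pm\pm g\one_{\{\pm\theta>0\}} .
\end{equation}
Moreover $\mu_\pm=\mu^t_\pm\,dt$ are finite on $Q$, and with $\lambda=\mu_+-\mu_-$,
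\begin{equation}\label{chit}
\partial_t\chi=\lambda+f\one_{\{\theta=0\}} .
\end{equation}
\item[(c)] For a.e.\ $x\in B$ the function $\chi(x,\cdot)$ has bounded variation on $J$, and
\begin{equation}\label{atoms}
\lambda=\int_B\ \sum_{t\in J}\big(\chi(x,t+)-\chi(x,t-)\big)\,\delta_{(x,t)}\ dx .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
Let a subscript $\tau$ denote the average over $(t,t+\tau)$, and let $\xi\in C_c^\infty(\Omega)$ equal
$1$ on $Q$. Multiplying $\partial_tu_\tau=\Delta\theta_\tau+f_\tau$ by $\xi^2\partial_t\theta_\tau$
gives
\[
\iint\xi^2\,\partial_tu_\tau\,\partial_t\theta_\tau
=\iint\xi\,\partial_t\xi\,|\nabla\theta_\tau|^2
+\xi\,\partial_t\theta_\tau\,(\xi f_\tau-2\nabla\xi\cdot\nabla\theta_\tau).
\]
Since $\partial_tu_\tau\,\partial_t\theta_\tau\ge c|\partial_t\theta_\tau|^2$, Young's inequality
bounds the left side independently of $\tau$. This proves (a).

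On the open set $\{\theta\ne0\}$ the function $\chi$ is locally constant, so $\Delta\theta=g$ there.
Covering this set by countably many cylinders, we see that the same holds on a.e.\ time slice. On such
a slice, Kato's inequality gives $\Delta(\theta-\eps)^+\ge g\one_{\{\theta>\eps\}}$ in $\{\theta>0\}$.
The inequality is trivial in $\{\theta<\eps\}$, so it holds everywhere. Letting $\eps\to0$, and doing
the same with $-\theta$, we obtain \eqref{slice}. The measures $\mu_\pm^t$ are singular by
Lemma~\ref{pot}(d). Integrating in $t$, in a slightly larger cylinder, shows that $\mu_\pm=\mu_\pm^t\,dt$
are finite on $Q$. Finally $\partial_t\chi=\Delta\theta-g=\lambda-g\one_{\{\theta=0\}}$, and $g=-f$
a.e.\ on $\{\theta=0\}$. This proves (b).

Since $\partial_t\chi$ is a finite measure, $\chi(x,\cdot)\in BV(J)$ for a.e.\ $x$, and $\lambda$
disintegrates with respect to $dx$ into the measures
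$\lambda^x=D\chi(x,\cdot)-f\one_{\{\theta=0\}}\,dt$; see \cite[Section 3.11]{AFP}. By (b), $\lambda$ is
singular with respect to $dx\,dt$. Thus $\lambda^x$ is the singular part of $D\chi(x,\cdot)$ for a.e.\
$x$, and we must show that its Cantor part vanishes.

Let $I\subset J$ be an interval with rational endpoints. Apply Lemma~\ref{pot}(d) to
$\int_I\theta^\pm\,dt$. By \eqref{slice}, the densities of $\pi_\#(\mu_\pm\res B\times I)$ vanish at
a.e.\ $x$ such that $\theta(x,\cdot)=0$ on $I$. Their difference is $\lambda^x(I)$. It follows that, for
a.e.\ $x$, the measure $\lambda^x$ vanishes on every open interval on which $\theta(x,\cdot)=0$. Every
point of continuity of $\chi(x,\cdot)$ at which $|\chi|<1$ lies in such an interval. The Cantor part
gives no mass to the countably many discontinuities, nor to the level sets $\{\chi(x,\cdot)=\pm1\}$
\cite[Proposition 3.92]{AFP}. So it is zero.
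\end{proof}

\section{The transition time is approximately differentiable}

The theorem of this section does not involve equation \eqref{eq}. It will be applied to $v=\theta^\pm$.
For a unit vector $e$, put $H_e(y)=\frac12\big((y\cdot e)^+\big)^2$.

\begin{theorem}\label{key}
Let $B$ be a ball, $I=(t_1,t_2)$, and let $v\ge0$ be continuous on $\overline{B\times I}$. Suppose that
$\sigma=\Delta v$ is a finite signed measure on $B\times I$, with $|\sigma|(B\times\{t\})=0$ for every $t$.
Let $E\subset B$, $T:E\to I$ and $h:E\to(0,\infty)$ be Borel, and suppose that
\begin{enumerate}
\item[(i)] $v(x,t)=0$ whenever $x\in E$ and $t\le T(x)$;
\item[(ii)] the restriction of $\sigma$ to the graph of $T$ is
$\sigma^E=\int_Eh(x)\,\delta_{(x,T(x))}\,dx$.
\end{enumerate}
Then $T$ is approximately differentiable a.e.\ on $E$. Moreover, if $w(x,t)=\int_{t_1}^tv(x,s)\,ds$, then
\begin{equation}\label{fast}
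\lim_{\tau\downarrow0}\tau^{-2}\,w(x,T(x)+\tau)=\infty\qquad\text{for a.e.\ $x\in E$ with }\nabla T(x)=0.
\end{equation}
\end{theorem}

We will use two results of Caffarelli \cite{C1,C2} on solutions $U\ge0$ of $\Delta U=\one_{\{U>0\}}$ in
$\R^n$ with $U(0)=0$. First, $U$ is convex. Second, if $\{U=0\}$ has positive density at one of its boundary
points, then its boundary is a $C^1$ hypersurface near that point, so that the density is $\frac12$.

\begin{proof}
The function $w$ is continuous and nondecreasing in $t$, and
\begin{equation}\label{lapw}
\Delta w(\cdot,t)=\pi_\#\big(\sigma\res B\times(t_1,t)\big).
\end{equation}
Every level set of $T$ is null, because $h>0$ and $|\sigma|$ does not charge time slices.

\step{Step 1. Good points.}
Almost every $x\in E$ is a point of density of $E$, is a Lebesgue point of $h\one_E$, and satisfies
\begin{equation}\label{growth}
|\sigma|(B_r(x)\times I)\le M(x)\,r^n\qquad\text{for all }r>0.
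\end{equation}
We claim that a.e.\ $x\in E$ also satisfies
\begin{gather}
w(x,t)>0\qquad\text{for all }t>T(x),\label{positive}\\
\lim_{\eps\to0}\ \limsup_{r\to0}\ r^{-n}\,|\sigma-\sigma^E|\big(B_r(x)\times(t_1,T(x)+\eps)\big)=0.\label{rest}
\end{gather}
Disintegrate $\sigma-\sigma^E$ as $\int_B\delta_x\otimes\kappa^x\,dx$ plus a measure carried by
$N\times I$, where $|N|=0$. By (ii), $\kappa^x(\{T(x)\})=0$ for a.e.\ $x\in E$. For a.e.\ $x\in E$ and all
rational $q\in I$, the density of $\Delta w(\cdot,q)$ at $x$ is
\[
h(x)\one_{\{T(x)<q\}}+\kappa^x((t_1,q)),
\]
and by Lemma~\ref{pot}(d) it vanishes if $w(x,q)=0$. Taking $q<T(x)$ and using (i), we find
$|\kappa^x|((t_1,T(x)])=0$. For $q>T(x)$ close to $T(x)$ the density is therefore positive, which gives
\eqref{positive}. The density of $\pi_\#(|\sigma-\sigma^E|\res B\times(t_1,q))$ is $|\kappa^x|((t_1,q))$. It
tends to $0$ as $q\downarrow T(x)$, which gives \eqref{rest}. We call $x$ \emph{good} if it has all these
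properties.

\step{Step 2. Blow-ups are flat.}
For good $x$ set
\[
U_{x,r}(y)=\frac{w(x+ry,T(x))}{h(x)r^2},\qquad
K_{x,r}=\{y:\ x+ry\in E,\ T(x+ry)\ge T(x)\}.
\]
Then $U_{x,r}=0$ on $K_{x,r}$. By \eqref{lapw} and \eqref{rest}, $\Delta U_{x,r}-(1-\one_{K_{x,r}})\to0$
locally in total variation. Lemma~\ref{pot}(a) gives $\avg_{B_R}U_{x,r}\le C(x)R^2$ when $Rr$ is small.
Every sequence of radii tending to $0$ thus has a subsequence $r_j$ along which $U_{x,r_j}\to U$ in
$L^1_{loc}$ and $\one_{K_{x,r_j}}\to k$ weakly$^*$ in $L^\infty$. Here $U\ge0$, $U(0)=0$, $\Delta U=1-k$ and
$kU=0$. By Lemma~\ref{pot}(d), $k=\one_K$ a.e., where $K=\{U=0\}$. So $\Delta U=\one_{\{U>0\}}$, and $K$ is a
closed convex set containing $0$.

Let $d(r)=d_x(r)=|K_{x,r}\cap B_1|/|B_1|$, which is continuous in $r$. Along the subsequence,
\[
d(\rho r_j)\to D(\rho)=\frac{|K\cap B_\rho|}{|B_\rho|}\qquad\text{locally uniformly in }\rho>0.
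\]
The sets $\rho^{-1}K$ decrease to a cone $K_\infty\subset K$ as $\rho\to\infty$, so $D$ is nonincreasing.
Suppose that $D=c\in(0,1)$ on $[1,\infty)$. Then $|K\setminus K_\infty|=0$, so $K$ has density $c$ at the
origin, and Caffarelli's theorem gives $c=\frac12$.

It follows that $d(r)$ has a limit as $r\to0$. If not, choose $\liminf d<c<c'<\limsup d$ with $c\ne\frac12$.
Take $R_j\to0$ with $d(R_j)\ge c'$, and let $r_j$ be the largest $r<R_j$ with $d(r)=c$. Pass to a subsequence as
above. Then $D(1)=c$ and $D\le c$ on $[1,\infty)$, so $R_j/r_j\to\infty$. Since $d\ge c$ on $[r_j,R_j]$, we get
$D=c$ on $[1,\infty)$, a contradiction. Every $D$ is therefore constant and equal to $\lim d$, and this limit
is $0$, $\frac12$ or $1$.

The limit $0$ occurs only on a null set. Otherwise there are $r_0>0$ and $E'\subset E$ of positive measure such
that $d_x(r)<2^{-n-2}$ for $x\in E'$, $r<r_0$. Choose a ball $B'$ of diameter $r<r_0$ with
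$|E'\cap B'|>|B'|/2$. The level sets of $T$ are null, so $T(y)>T(x)$ for exactly half of the pairs
$(x,y)\in(E'\cap B')^2$. Hence some $x\in E'\cap B'$ has $d_x(r)\ge|B'|/(4|B_r|)=2^{-n-2}$, a contradiction. The
limit $1$ is excluded in the same way, using the pairs with $T(y)<T(x)$.

So for a.e.\ $x\in E$ every limit has $D\equiv\frac12$. Being convex, $K$ is then a half-space
$\{y\cdot e\le0\}$. The function $U-H_e$ is harmonic and vanishes on $K$, so $U=H_e$. Thus there are unit vectors
$e(x,r)$ such that
\begin{equation}\label{flat}
U_{x,r}-H_{e(x,r)}\to0\quad\text{in }L^1_{loc}\quad\text{as }r\to0 .
\end{equation}

By the theorems of Egorov and Lusin, we can cover almost all of $E$ by countably many compact sets $F$ of good
points on which $h$ and $T$ are continuous, $M(x)$ is bounded, and \eqref{flat} is uniform. Fix one such $F$.
From now on $r_j=2^{-j}$. We have
\begin{equation}\label{slow}
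|e(y,r_{k+1})-e(y,r_k)|+|e(y,r_k)-e(x,r_k)|\to0\qquad(k\to\infty),
\end{equation}
uniformly for $x,y\in F$ with $|x-y|\le r_k$. For the first term this follows from the homogeneity of $H_e$.
For the second, the functions $w(\cdot,T(x))$ and $w(\cdot,T(y))$ are ordered. So are their limits $H_e$ and
$H_{e'}(\cdot-\xi)$ along any convergent sequence of rescalings, and this forces $e=e'$.

\step{Step 3. A cancellation estimate.}
For a function $p$ on $\R^n$ write $p_j=r_j^{-n}p(\cdot/r_j)$. Let $\varrho\in C_c^\infty(B_{1/2})$ be radial and
nonnegative with integral $1$, and let $\phi=\varrho*\varrho$. For $z=(y,t)$ define
\[
G_j(z)=D^2\big(\phi_j*w(\cdot,t)\big)(y).
\]
Since $\phi$ is even, \eqref{flat} gives
\begin{equation}\label{hess}
G_j(y,T(y))=\tfrac12h(y)\,e(y,r_j)\otimes e(y,r_j)+o(1)\qquad\text{uniformly for }y\in F.
\end{equation}
Away from this graph $G_j$ need not be bounded. We cut it off by means of a Lipschitz function, in the spirit of
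the suppressed kernels of \cite{NTV}. Put
\begin{gather*}
\delta(y,t)=\min_{x\in F}\big(|y-x|+\sqrt{w(x,t)}\big),\\
Z_j=\{\delta\le r_j\},\qquad\sigma_j=\sigma\res Z_j,\qquad m_j=\pi_\#\sigma_j .
\end{gather*}
The function $\delta$ is $1$-Lipschitz in $y$, nondecreasing in $t$, and zero on the graph of $T$ over $F$. We
take $j\ge j_0$, where $8r_{j_0}<\operatorname{dist}(F,\partial B)$. If $(y,t)\in Z_j$, there is $x\in F$ with
$|y-x|\le r_j$ and $w(x,t)\le r_j^2$. By \eqref{growth} and Lemma~\ref{pot}(a),
$\avg_{B_{2r_j}(x)}w(\cdot,t)\le Cr_j^2$. Therefore
\begin{equation}\label{bounds}
\begin{gathered}
|G_j|+|G_{j+1}|\le C\quad\text{on }Z_j,\\
|\sigma_j|(B_\rho(y)\times I)\le C\rho^n\quad\text{for all }y\in\R^n,\ \rho\ge r_j .
\end{gathered}
\end{equation}
For $x_0\in F$ and $j\ge k\ge j_0$ let $\eta_k(y)=\phi_k(y-x_0)$ and
\[
A_{j,k}(x_0)=\int\eta_k(y)\,(G_{j+1}-G_j)(z)\,d\sigma_j(z).
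\]
We claim that there are measures $\epsilon_j\ge0$ on $\R^n$, independent of $x_0$ and $k$, such that
\begin{equation}\label{cancel}
|A_{j,k}(x_0)|\le C2^{k-j}+Cr_k^{-n}\epsilon_j(B_{2r_k}(x_0)),\qquad\sum_j\epsilon_j(\R^n)<\infty .
\end{equation}

It is enough to treat one entry $\partial_a\partial_b$ of the matrix. The function $\varrho_1-\varrho$ is radial
with integral zero, so it equals $\Delta\zeta$ for a radial $\zeta\in C_c^\infty(B_{1/2})$. Set
\[
p=\partial_a\zeta,\qquad q=\partial_b(\varrho_1+\varrho),\qquad\psi=p*q .
\]
Then $p$ and $q$ are odd, $\psi$ is even and supported in $B_1$, and
$\partial_a\partial_b(\phi_1-\phi)=\Delta\psi$. By \eqref{lapw}, our entry of $A_{j,k}$ is
\[
\iint\eta_k(y)\,\psi_j(y-y')\,\one_{\{t'<t\}}\,d\sigma(y',t')\,d\sigma_j(y,t).
\]
Where the integrand is not zero, $\delta(y',t')\le\delta(y,t)+r_j\le r_{j-1}$. By \eqref{bounds}, we may thus
replace $\sigma$ by $\sigma_j$ with an error of at most
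\[
Cr_k^{-n}\,|\sigma|\big((Z_{j-1}\setminus Z_j)\cap(B_{2r_k}(x_0)\times I)\big).
\]
Next write $\psi_j(y-y')=\int p_j(y-x)q_j(x-y')\,dx$. Moving the argument of $\eta_k$ by a distance at most $r_j$
changes its value by at most $Cr_jr_k^{-n-1}$. Also, by \eqref{bounds}, the integral of
$(|p_j|*|q_j|)(y-y')$ against $|\sigma_j|\otimes|\sigma_j|$ over $y\in B_{3r_k}(x_0)$ is at most $Cr_k^n$. So each
such move costs at most $C2^{k-j}$.

First replace $\eta_k(y)$ by $\eta_k(\frac{y+y'}2)$. Everything except $\one_{\{t'<t\}}$ is now symmetric in
$(y,t)$ and $(y',t')$, and $\{t=t'\}$ is null for $|\sigma_j|\otimes|\sigma_j|$. Hence $\one_{\{t'<t\}}$ may be
replaced by $\frac12$. Then replace $\eta_k(\frac{y+y'}2)$ by $\eta_k(x)$. What remains is
\[
-\frac12\int\eta_k\,(p_j*m_j)\,(q_j*m_j)\,dx .
\]
This proves the first inequality in \eqref{cancel}, with
\[
\epsilon_j=\pi_\#\big(|\sigma|\res(Z_{j-1}\setminus Z_j)\big)+\big(|p_j*m_j|^2+|q_j*m_j|^2\big)\,dx .
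\]

The sets $Z_{j-1}\setminus Z_j$ are disjoint, so the first terms have summable masses. For the others, let $P$ be
the Bessel kernel with $\widehat P(\xi)=(1+|\xi|^2)^{-n}$, which is bounded and decays exponentially. Put
$\mathcal E_j(m)=\iint P_j(y-y')\,dm(y)\,dm(y')\ge0$. The functions $\hat p$ and $\hat q$ are Schwartz functions
vanishing at $0$, so $|\hat p(\xi)|^2+|\hat q(\xi)|^2\le C(\widehat P(\xi/2)-\widehat P(\xi))$. By Plancherel's
theorem,
\[
\|p_j*m_j\|_2^2+\|q_j*m_j\|_2^2\le C\big(\mathcal E_{j+1}(m_j)-\mathcal E_j(m_j)\big).
\]
By \eqref{bounds}, $(P_j+P_{j+1})*\pi_\#|\sigma_j|\le C$. Hence $\mathcal E_j(m_j)\le C$ and
\[
|\mathcal E_{j+1}(m_j)-\mathcal E_{j+1}(m_{j+1})|\le C|\sigma|(Z_j\setminus Z_{j+1}).
\]
The sum over $j$ therefore telescopes up to a summable error, and \eqref{cancel} follows.

\step{Step 4. The normal converges.}
Define
\[
G^N=\one_{Z_{j_0}}G_{j_0}+\sum_{j=j_0}^{N-1}\one_{Z_j}(G_{j+1}-G_j).
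\]
The sets $Z_j$ decrease, so at each point this sum telescopes, and $|G^N|\le C$ by \eqref{bounds}. Let $G^*$ be a
weak$^*$ limit in $L^\infty(|\sigma|)$ of a subsequence. On $Z_k$ we have
$G^N-G_k=\sum_{j=k}^{N-1}\one_{Z_j}(G_{j+1}-G_j)$ for $N>k$, so
\begin{equation}\label{tail}
\Big|\int\eta_k\,(G^*-G_k)\,d\sigma_k\Big|\le\sum_{j\ge k}|A_{j,k}(x_0)| .
\end{equation}
The function $\gamma(y)=G^*(y,T(y))$ is defined a.e.\ on $F$ and is bounded. Let $x_0\in F$ be a point of density
of $F$ and a Lebesgue point of $\gamma\one_F$ such that
\begin{equation}\label{small}
r_k^{-n}\sum_{j\ge k}\epsilon_j(B_{2r_k}(x_0))\to0 .
\end{equation}
This holds for a.e.\ $x_0$. Indeed, for every $L$ the upper limit is a.e.\ bounded by $C$ times the density of
$\sum_{j\ge L}\epsilon_j$, and these densities decrease to $0$ a.e.

Let $\sigma^F=\sigma^E\res(F\times I)$. By \eqref{positive} and the continuity of $w$, for every $\eps>0$ and all
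large $k$, the points of $Z_k$ lying over $B_{r_k}(x_0)$ have $t<T(x_0)+\eps$. By \eqref{rest}, and since $x_0$ is
a Lebesgue point of $h\one_E$ and a point of density of $F$,
\begin{equation}\label{graph}
\sup_{j\ge k}|\sigma_j-\sigma^F|(B_{r_k}(x_0)\times I)=o(r_k^n).
\end{equation}
By \eqref{slow} and \eqref{hess}, $G_{j+1}-G_j\to0$ uniformly on the graph over $F$. Together with \eqref{bounds} and
\eqref{graph}, this shows that $A_{k+l,k}(x_0)\to0$ as $k\to\infty$, for each fixed $l$. Using \eqref{cancel} and
\eqref{small} for the terms with $l$ large, we conclude that the right side of \eqref{tail} tends to $0$. By
\eqref{graph}, \eqref{slow} and \eqref{hess}, the integral on the left side equals
\[
\int_F\eta_k(y)\big(\gamma(y)-G_k(y,T(y))\big)h(y)\,dy+o(1)
=h(x_0)\big(\gamma(x_0)-G_k(x_0,T(x_0))\big)+o(1).
\]
So $e(x_0,r_k)\otimes e(x_0,r_k)$ converges. By \eqref{slow}, $e(x_0,r_k)$ converges as well, to a vector
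$e(x_0)$. We have shown that
\begin{equation}\label{unique}
U_{x,r}\to H_{e(x)}\quad\text{in }L^1_{loc}\text{ as }r\to0,\qquad\text{for a.e.\ }x\in E.
\end{equation}

\step{Step 5. Conclusion.}
Passing to smaller compact sets, we may assume that $e$ is continuous on $F$ and that \eqref{unique} is uniform on
$F$. Fix $x_0\in F$, and let $e=e(x_0)$ and $\mathcal C=\{\xi:\xi\cdot e\ge|\xi|/2\}$. There is a compact
neighborhood $F'$ of $x_0$ in $F$ such that
\[
x,y\in F',\quad y-x\in\mathcal C\quad\Longrightarrow\quad T(y)\le T(x).
\]
Otherwise we could rescale the inequality $w(\cdot,T(y))\ge w(\cdot,T(x))$ around $x$ by the factor $|y-x|$, along
a sequence of offending pairs tending to $x_0$. The limit would be $H_e(\cdot-\xi)\ge H_e$ for a unit vector
$\xi\in\mathcal C$, which is false at the point $\xi$.

Define $\widetilde T(x)=\sup\{T(y):y\in F',\ y-x\in\mathcal C\}$, with $\sup\emptyset=t_1$. This is a bounded Borel
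function which agrees with $T$ on $F'$ and is nonincreasing in every direction of $\mathcal C$. Hence it belongs
to $BV_{loc}$, and so it is approximately differentiable a.e.\ \cite[Theorem 3.83]{AFP}. This proves the first
assertion.

Finally, let $x$ be a point of density of $F$ with $\nabla T(x)=0$, and let $R>1$. There are points $y_\tau\in F$
with $(y_\tau-x)/\tau\to-Re(x)$ and $T(y_\tau)\le T(x)+\tau$ for small $\tau$. By Lemma~\ref{pot}(a) and
\eqref{unique},
\begin{align*}
\tau^{-2}w(x,T(x)+\tau)&\ge\tau^{-2}\avg_{B_\tau(x)}w(\cdot,T(y_\tau))-CM(x)\\
&\ge\tfrac12h(x)(R-1)^2-CM(x)-o(1).
\end{align*}
Since $R$ is arbitrary, \eqref{fast} follows.
\end{proof}

\section{The heat flux is rectifiable}

We will need the following result \cite[Theorem 1.1]{AMTV}.

\begin{theorem}[Azzam, Mourgoglou, Tolsa, Volberg]\label{amtv}
Let $n\ge3$, and let $D_1,D_2\subset\R^n$ be disjoint domains with harmonic measures $\omega_1,\omega_2$. Suppose
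that $\omega_1$ and $\omega_2$ are mutually absolutely continuous on a Borel set
$A\subset\partial D_1\cap\partial D_2$. Then $A$ contains a countably $(n-1)$-rectifiable set $A'$ with
$\omega_1(A\setminus A')=0$, on which $\omega_1$, $\omega_2$ and $\HH^{n-1}$ are mutually absolutely continuous.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
We work in a cylinder $Q=B\times J$ as in Theorem~\ref{energy}. We use a Borel representative of $\chi$ which is
right continuous in $t$ for a.e.\ $x$. For these $x$ and for every $t$, we have $\chi(x,t)=\pm1$ whenever
$\pm\theta(x,t)>0$.

Call $z_0=(x_0,t_0)$ a \emph{front point} if there are $\ell=Vs-y\cdot\nu$ with $|\nu|=1$, and numbers $u_-<u_+$,
such that $\chi_{z_0}=u_+\one_{\{\ell>0\}}+u_-\one_{\{\ell<0\}}$ satisfies
\begin{equation}\label{front}
\lim_{r\to0}\ \sup_{|s|\le R}\int_{B_R}|\chi(x_0+ry,t_0+rs)-\chi_{z_0}(y,s)|\,dy=0\qquad\text{for every }R.
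\end{equation}
Sets and data defined by limits of this kind are Borel, as in \cite[Proposition 3.69]{AFP}. By the Lebesgue
decomposition there is a Borel set $S$ with $|\lambda|(S)=0$ and $\mu\res(Q\setminus S)\ll|\lambda|$. The first two
steps show that $\mu\ll\HH^n$ and that $\mu$-a.e.\ point is a front point.

\step{Step 1. Moving fronts.}
By \eqref{atoms}, $|\lambda|$ vanishes on sets whose spatial projection is null, so $|\lambda|\ll\HH^n$. It is
carried by the set of jumps of the functions $\chi(x,\cdot)$. By the Lusin--Novikov theorem this set is a
countable union of graphs of Borel functions $T:E\to J$. We consider upward jumps; for downward jumps one
replaces $u$ by $-u$, which solves an equation of the same type. At an upward jump $\chi(x,T(x)-)<1$. After a
countable subdivision we may therefore assume that there are $t_1\in J$ and $c\in(0,1)$ with
\[
T(x)>t_1+c,\qquad\chi(x,\cdot)\le1-c\ \text{ on }(t_1,T(x))\qquad\text{for all }x\in E.
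\]

Let $v=\theta^+$ and $I=(t_1,\sup J)$. Then (i) of Theorem~\ref{key} holds. By Theorem~\ref{energy}(b),
$\sigma=\Delta v$ is a finite measure which does not charge time slices. On the graph of $T$ it equals $\mu_+$,
which is at least $\lambda$. Remove from $E$ a null set carrying the singular part of the projection of this
restriction. Then (ii) holds with $h(x)\ge\chi(x,T(x)+)-\chi(x,T(x)-)>0$. So $T$ is approximately differentiable
a.e.\ on $E$.

The integrand in \eqref{incr} is nonnegative. For $x\in E$, $\tau<c$ and $T(x)-\tau<t<T(x)$, it is at least
$c\,\theta^+(x,t+\tau)$. Thus
\[
\int_Ew(x,T(x)+\tau)\,dx\le C\tau^2 .
\]
By Fatou's lemma and \eqref{fast}, $\nabla T\ne0$ a.e.\ on $E$.

Cover almost all of $E$ by compact sets on which the one-sided limits $\chi(x,T(x)\pm)$ are attained uniformly and
are continuous in $x$. Let $x_0$ be a point of density of such a set, with $\nabla T(x_0)\ne0$. Since
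$r^{-1}(T(x_0+ry)-T(x_0))\to\nabla T(x_0)\cdot y$ locally in measure, \eqref{front} holds at $(x_0,T(x_0))$ with
\[
\nu=\frac{\nabla T(x_0)}{|\nabla T(x_0)|},\qquad V=\frac1{|\nabla T(x_0)|},\qquad u_\pm=\chi(x_0,T(x_0)\pm).
\]
So $|\lambda|$-a.e.\ point is a front point.

\step{Step 2. Stationary fronts.}
On $S$ we have $\mu_+=\mu_-$, so $\mu_+^t\res S_t=\mu_-^t\res S_t$ for a.e.\ $t$. Fix such a $t$ for which, in
addition, \eqref{slice} holds, $\theta(\cdot,t)\in H^1(B)$ and $g(\cdot,t)\in L^2(B)$. Let $\mu^t=\mu^t_++\mu^t_-$. We
claim that for $\mu^t$-a.e.\ $x\in S_t$ there are a hyperplane $\Pi$ through $0$ and a number $a\in(0,\infty)$ such
that
\begin{equation}\label{tangent}
r^{1-n}\mu_\pm^t(x+r\,\cdot)\rightharpoonup a\,\HH^{n-1}\res\Pi .
\end{equation}
To prove this we may assume $n\ge3$. Indeed, adding two dummy variables multiplies the measures, and their
rescalings, by Lebesgue measure on $\R^2$.

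Let $D=\{x\in B:\theta(x,t)>0\}$, let $\xi\in C_c^\infty(B)$, and put $v=\xi\theta^+(\cdot,t)$. Then $v\in H^1_0(D)$
and $\Delta v=\xi\mu_+^t+\tilde g$, where $\tilde g\in L^2$ vanishes a.e.\ outside $D$. For
$\varphi\in C_c^\infty(\R^n)$, let $H\varphi(x)=\int\varphi\,d\omega_D^x$ be the solution of the Dirichlet problem in
$D$. It is classical that $\varphi-H\varphi\in H_0^1(D)$. Hence
\[
\int\varphi\xi\,d\mu_+^t+\int\varphi\tilde g=-\int\nabla v\cdot\nabla\varphi
=-\int_D\nabla v\cdot\nabla(\varphi-H\varphi)=\int_D\tilde g\,(\varphi-H\varphi).
\]
This says that $\xi\mu_+^t=-\int_D\tilde g(x)\,\omega_D^x\,dx$. So $\mu^t_+$ vanishes on every set which is null for
the harmonic measures $\omega_i^+$ of all the components $D_i^+$ of $D$. The same holds for $\mu_-^t$ and the
harmonic measures $\omega_j^-$ of the components $D_j^-$ of $\{x\in B:\theta(x,t)<0\}$.

Take densities of all these harmonic measures with respect to a common finite measure. The measure
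$\mu^t\res S_t$ is carried by the countably many sets $A_{ij}\subset\partial D_i^+\cap\partial D_j^-$ on which the
densities of $\omega_i^+$ and $\omega_j^-$ are both positive. On $A_{ij}$ it is absolutely continuous with respect to
$\omega_i^+$. By Theorem~\ref{amtv}, $\mu^t\res S_t$ is absolutely continuous with respect to $\HH^{n-1}$ and is
carried by a countably $(n-1)$-rectifiable set. Now \eqref{tangent} follows from the existence of approximate
tangent planes \cite[Theorem 2.83]{AFP} and the Besicovitch differentiation theorem.

Since $\mu^t$ is singular, we also have $\int_{B_r(x)}|g(\cdot,t)|=o(r^{n-1})$ at $\mu^t$-a.e.\ $x\in S_t$, and
$\theta(x,t)=0$. By Lemma~\ref{pot}(a) and (c), the functions $r^{-1}\theta^\pm(x+r\,\cdot,t)$ are precompact in
$L^1_{loc}$. Any pair of limits $v_\pm\ge0$ satisfies $v_+v_-=0$ a.e.\ and $\Delta v_\pm=a\HH^{n-1}\res\Pi$. On each
side of $\Pi$, each of $v_\pm$ is either positive or identically zero, and neither vanishes on both sides. So
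$v_+>0$ on one side and $v_->0$ on the other. The only possible limits of $\chi(x+r\,\cdot,t)$ in $L^1_{loc}$ are
therefore the two functions $-\sgn(y\cdot\nu)$, with $\nu$ a unit normal to $\Pi$, and every sequence $r\to0$ has a
subsequence along which one of them is the limit. By continuity in $r$, only one of them occurs:
\begin{equation}\label{static}
\chi(x+ry,t)\to-\sgn(y\cdot\nu)\quad\text{in }L^1_{loc}(\R^n).
\end{equation}

Let $S^M$ be the set of $(x,t)\in S$ such that $\mu^t(B_r(x))\le Mr^{n-1}$ for $r<1/M$. By \eqref{tangent}, these sets
cover $\mu$-almost all of $S$. Integrating in $t$, we see that $\mu\res S^M$ gives mass at most $CMr^n$ to every
space-time ball of small radius $r$. Hence $\mu\res S\ll\HH^n$. By the Besicovitch theorem, $\mu$-a.e.\ $z\in S$
satisfies $\mu(B_r(z))=O(r^n)$ and $|\lambda|(B_r(z))=o(r^n)$. By \eqref{chit},
$|\partial_t\chi|(B_r(z))=o(r^n)$. Together with \eqref{static}, this gives \eqref{front} at $\mu$-a.e.\ point of
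$S$, with $V=0$ and $u_\pm=\pm1$.

\step{Step 3. Front points lie on hypersurfaces.}
This is the usual rectifiability of jump sets; compare \cite{DN}. Cover $\mu$-almost all of $Q$ by countably many
compact sets $F$ of front points, on which \eqref{front} is uniform and $\ell=\ell_z$ and $u_\pm$ are continuous in
$z$. Suppose that $z_i\ne z_i'$ tend to $z$ in $F$, and that $(z_i'-z_i)/\rho_i\to\xi$, where $\rho_i=|z_i'-z_i|$. Both
$\chi(z_i+\rho_i\,\cdot)$ and $\chi(z_i'+\rho_i\,\cdot)$ tend to $\chi_z$. So $\chi_z(\cdot+\xi)=\chi_z$, that is,
$\ell_z(\xi)=0$. Thus $\ell_z(z'-z)=o(|z'-z|)$ uniformly on $F$. By Whitney's extension theorem, $F$ lies in a $C^1$
hypersurface $\Sigma$ whose tangent plane at each $z\in F$ is $\{\ell_z=0\}$. Since $\mu\ll\HH^n$, we can write
$\mu_\pm\res F=\vartheta_\pm\,\HH^n\res\Sigma$.

\step{Step 4. The blow-up of the temperature.}
With respect to $\mu$, almost every $z_0\in F$ is a Lebesgue point of $\vartheta_\pm$ on $\Sigma$, has
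$\vartheta_+(z_0)+\vartheta_-(z_0)>0$, and satisfies
\[
\mu(B_r(z_0)\setminus F)+\iint_{B_r(z_0)}|g|=o(r^n).
\]
Fix such a point. Set $a_\pm=\vartheta_\pm(z_0)\sqrt{1+V^2}$, $\theta_r=r^{-1}\theta(z_0+r\,\cdot)$ and
$\Sigma^r=r^{-1}(\Sigma-z_0)$. The surfaces $\Sigma^r$ converge to $\{\ell=0\}$ locally in $C^1$. By the coarea
formula, for each $R$ the function
\[
\beta_r(s,R)=\sum_\pm\big|\Delta\theta_r^\pm(\cdot,s)-a_\pm\HH^{n-1}\res(\Sigma^r)_s\big|(B_R)
\]
tends to $0$ in $L^1_{loc}(ds)$. Given a sequence $r\to0$, pass to a subsequence along which, for every $R$, this
convergence holds a.e.\ and is eventually dominated on each bounded interval.

Since $u_-<1$, \eqref{front} shows that $\theta_r^+(\cdot,s)$ vanishes on $B_R\cap\{\ell(\cdot,s)<0\}$ outside a set of
measure $o(1)$, uniformly for bounded $s$. Since $u_+>-1$, the same holds for $\theta_r^-(\cdot,s)$ on the other side.
For $|s|\le s_0$, $R>2|V|s_0$ and small $r$, Lemma~\ref{pot}(b) and (c) give
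\[
\|\theta_r^\pm(\cdot,s)\|_{W^{1,1}(B_R)}\le C\big(1+\beta_r(s,8R)\big).
\]
For a.e.\ $s$ the functions $\theta_r^+(\cdot,s)$ are thus precompact in $W^{1,1}_{loc}(\R^n)$. Any limit vanishes on
$\{\ell(\cdot,s)<0\}$ and has the same Laplacian as $a_+\ell^+(\cdot,s)$, so it equals $a_+\ell^+(\cdot,s)$. In the same
way $\theta_r^-(\cdot,s)\to a_-\ell^-(\cdot,s)$. Dominated convergence in $s$ gives the second limit in \eqref{reg},
with its gradient. The limit does not depend on the sequence. The first limit in \eqref{reg} follows from
\eqref{front}, because $u=\chi+b(\theta)$ and $\theta(z_0)=0$. So $z_0$ is regular.

We have found a countably $n$-rectifiable Borel set $\RR'\subset\RR$ such that, in $Q$,
$\mu_\pm=a_\pm(1+V^2)^{-1/2}\HH^n\res\RR'$. Consider the measure $\mu+|g|\,dx\,dt$. It vanishes on
$\RR\cap Q\setminus\RR'$, since regular points are not Lebesgue points of $u$. It has positive upper $n$-density at
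every regular point, since $\Delta|\theta_r|\to(a_++a_-)\Delta\ell^+\ne0$ there. By \cite[Theorem 2.56]{AFP},
$\HH^n(\RR\cap Q\setminus\RR')=0$. This proves that $\RR$ is rectifiable and gives the first equality in \eqref{flux}.

The tangential gradient of $t$ on $\{\ell=0\}$ has length $(1+V^2)^{-1/2}$. The coarea formula therefore gives the
rectifiability of a.e.\ slice and the second equality in \eqref{flux}. Finally, \eqref{phase} follows from
\eqref{chit}, \eqref{flux} and \eqref{stefan}.
\end{proof}

\section{The free boundary need not be a hypersurface}

In this section we consider the model case. We use the standard existence, uniqueness and comparison results for
bounded solutions \cite{F,V}. These solutions are continuous in time with values in $L^1_{loc}$.

\begin{proof}[Proof of Theorem~\ref{ex}]
(a) Let $K\subset\R^n$ be a product of Cantor sets of positive length. Take $u_0=-1$ on $K$ and $u_0=2$ elsewhere. Then
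$u\ge-1$, so $\theta\ge0$. In a ball disjoint from $K$, compare $\theta$ with the caloric function which has initial
value $1$ and lateral value $0$. This shows that $\theta>0$ off $K$, so
$\Gamma_t=\{\theta(\cdot,t)=0\}\subset K$. Since $u(\cdot,t)\to u_0$ in $L^1_{loc}$, there is $t_0>0$ such that
$|\Gamma_t|>0$ for $0<t<t_0$. If $\mu$ vanished on $\R^n\times I$ for an open interval $I\subset(0,t_0)$, then $\theta$
would be caloric there. It would then be positive by the strong maximum principle, which is not the case.

(b) We start with a barrier. For $0\le t\le1$ let $R(t)=\min(\frac12+t,1)$, let $\rho$ be the distance to a fixed
center, and put
\[
\bar\theta=\begin{cases}3\big(1-e^{-L(\rho-R)}\big),&\rho\ge R,\\[2pt]
-Ae^{-Mt}(X-1),\quad X=e^{k(R^2-\rho^2)},&\rho<R,\end{cases}
\]
where $L=5n$, $k=8(n+1)$, $M=4k(n+1)$ and $A=(3L+2)e^M$. For $\rho>R$, the quantity $(\partial_t-\Delta)\bar\theta$ has
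the sign of $L-R'-(n-1)/\rho$, which is positive. For $\rho<R$,
\[
(\partial_t-\Delta)\bar\theta\ge Ae^{-Mt}\big[M(X-1)-X\big(2k(n+1)-4k^2\rho^2\big)\big]\ge0 .
\]
Here we use the choice of $k$ when $\rho\ge\frac14$, and the inequality $X\ge2$ when $\rho<\frac14$. On $\rho=R$ the
inner slope exceeds the outer slope by $2kRAe^{-Mt}-3L\ge2\ge2R'$. So $\bar\theta+\sgn\bar\theta$ is a supersolution of
\eqref{eq}. Also $\bar\theta\ge2$ for $\rho\ge R+\frac14$, and $\bar\theta\ge-N$ everywhere, where $N=Ae^k$.

Let $P_1,P_2$ be points of $\Pi=\{x_n=0\}$, and put $O_i=P_i+e_n$. Choose $\theta_0$ smooth and odd in $x_n$, with
$|\theta_0|\le2N$ and with nonvanishing gradient on its zero set, such that in $\{x_n>0\}$:
\begin{itemize}
\item $\theta_0<0$ in $B_{3/4}(O_1)$, and $\theta_0>0$ outside the closure of this ball;
\item $\theta_0\le-N$ in $B_{1/2}(O_1)$, and $\theta_0\ge N$ in $B_{1/2}(O_2)$;
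\item $|\theta_0|\le1$ outside $B_{3/4}(O_1)\cup B_{3/4}(O_2)$.
\end{itemize}
Let $u$ be the solution with data $\theta_0+\sgn\theta_0$. By uniqueness it is odd in $x_n$, so $\theta=0$ on $\Pi$. The
functions $\theta^\pm$ are subcaloric by \eqref{slice}. In $\{x_n>0\}$ they are therefore bounded by the caloric
extensions of $\theta_0^\pm\one_{\{x_n>0\}}$. If $|P_1-P_2|$ is large, it follows that for $t\le1$ and $x_n>0$ we have
$\theta\le2$ on $\overline{B_3(O_1)}$ and $-\theta\le2$ on $\overline{B_3(O_2)}$. We can now compare $\theta$ with the
barrier centered at $O_1$ in $B_3(O_1)\cap\{x_n>0\}$, and $-\theta$ with the barrier centered at $O_2$ in
$B_3(O_2)\cap\{x_n>0\}$. For $\frac12\le t\le1$ we obtain
\begin{equation}\label{signs}
\theta(\cdot,t)<0\ \text{ in }B_1(O_1),\qquad\theta(\cdot,t)>0\ \text{ in }B_1(O_2).
\end{equation}

Suppose that $\Gamma_t$ is an embedded $C^1$ hypersurface for such a $t$. It contains $P_1$ and avoids the balls
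$B_1(P_1\pm e_n)$, so it is tangent to $\Pi$ at $P_1$. Near any point of $\Pi$ at which $\Gamma_t$ is tangent to $\Pi$, it
is a graph which is symmetric in $x_n$, and so it coincides with $\Pi$. The set of such points is thus open and closed
in $\Pi$, and hence is all of $\Pi$. Every point of $\Pi$ is then the center of an open upper half-ball which misses
$\Gamma_t$. On this half-ball $\theta(\cdot,t)$ has a strict sign, since otherwise it would vanish on the whole ball by
oddness, and the center would not belong to $\Gamma_t$. This sign is locally constant along $\Pi$, and therefore
constant. This contradicts \eqref{signs}.
\end{proof}

\begin{thebibliography}{AMTV}

\bibitem[AFP]{AFP} L.~Ambrosio, N.~Fusco and D.~Pallara, {\it Functions of Bounded Variation and Free Discontinuity
Problems,} Oxford University Press, 2000.

\bibitem[APR]{APR} L.~Ambrosio, A.~C.~Ponce and R.~Rodiac, {\it Critical weak-$L^p$ differentiability of singular
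integrals,} Rev. Mat. Iberoam. 36 (2020), 2033--2072.

\bibitem[ACS1]{ACS1} I.~Athanasopoulos, L.~Caffarelli and S.~Salsa, {\it Regularity of the free boundary in parabolic
phase-transition problems,} Acta Math. 176 (1996), 245--282.

\bibitem[ACS2]{ACS2} I.~Athanasopoulos, L.~Caffarelli and S.~Salsa, {\it Phase transition problems of parabolic type:
flat free boundaries are smooth,} Comm. Pure Appl. Math. 51 (1998), 77--112.

\bibitem[AMTV]{AMTV} J.~Azzam, M.~Mourgoglou, X.~Tolsa and A.~Volberg, {\it On a two-phase problem for harmonic measure
in general domains,} Amer. J. Math. 141 (2019), 1259--1279; arXiv:1609.06133.

\bibitem[BMP]{BMP} M.~Bertsch, P.~de Mottoni and L.~A.~Peletier, {\it The Stefan problem with heating: appearance and
disappearance of a mushy region,} Trans. Amer. Math. Soc. 293 (1986), 677--691.

\bibitem[Bl]{B} I.~Blank, {\it Sharp results for the regularity and stability of the free boundary in the obstacle
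problem,} Indiana Univ. Math. J. 50 (2001), 1077--1112.

\bibitem[Ca1]{C1} L.~A.~Caffarelli, {\it The regularity of free boundaries in higher dimensions,} Acta Math. 139 (1977),
155--184.

\bibitem[Ca2]{C2} L.~A.~Caffarelli, {\it The obstacle problem revisited,} J. Fourier Anal. Appl. 4 (1998), 383--402.

\bibitem[CaE]{CE} L.~A.~Caffarelli and L.~C.~Evans, {\it Continuity of the temperature in the two-phase Stefan problem,}
Arch. Rational Mech. Anal. 81 (1983), 199--220.

\bibitem[ChK]{CK} S.~Choi and I.~Kim, {\it The two-phase Stefan problem: regularization near Lipschitz initial data by
phase dynamics,} Anal. PDE 5 (2012), 1063--1103.

\bibitem[DaK]{DaK} D.~Danielli and M.~Korten, {\it On the pointwise jump condition at the free boundary in the 1-phase
Stefan problem,} Commun. Pure Appl. Anal. 4 (2005), 357--366.

\bibitem[DOW]{DOW} C.~De Lellis, F.~Otto and M.~Westdickenberg, {\it Structure of entropy solutions for
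multi-dimensional scalar conservation laws,} Arch. Ration. Mech. Anal. 170 (2003), 137--184.

\bibitem[DN]{DN} G.~Del Nin, {\it Rectifiability of the jump set of locally integrable functions,} Ann. Sc. Norm. Super.
Pisa Cl. Sci. (5) 22 (2021), 1233--1240.

\bibitem[DiB]{DiB} E.~DiBenedetto, {\it Continuity of weak solutions to certain singular parabolic equations,} Ann. Mat.
Pura Appl. (4) 130 (1982), 131--176.

\bibitem[Du]{Du} G.~Duvaut, {\it R\'esolution d'un probl\`eme de Stefan (fusion d'un bloc de glace \`a z\'ero degr\'e),}
C. R. Acad. Sci. Paris S\'er. A 276 (1973), 1461--1463.

\bibitem[FRS]{FRS} A.~Figalli, X.~Ros-Oton and J.~Serra, {\it The singular set in the Stefan problem,} J. Amer. Math.
Soc. 37 (2024), 305--389.

\bibitem[Fr]{F} A.~Friedman, {\it The Stefan problem in several space variables,} Trans. Amer. Math. Soc. 133 (1968),
51--87.

\bibitem[GZ]{GZ} I.~G.~G\"otz and B.~B.~Zaltzman, {\it Nonincrease of mushy region in a nonhomogeneous Stefan problem,}
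Quart. Appl. Math. 49 (1991), 741--746.

\bibitem[KoM]{KM} M.~Korten and C.~Moore, {\it Regularity for solutions of the two-phase Stefan problem,} arXiv preprint,
June 2005.

\bibitem[MV]{MV} P.~Mattila and J.~Verdera, {\it Convergence of singular integrals with general measures,} J. Eur. Math.
Soc. 11 (2009), 257--271.

\bibitem[NTV]{NTV} F.~Nazarov, S.~Treil and A.~Volberg, {\it The $Tb$-theorem on non-homogeneous spaces that proves a
conjecture of Vitushkin,} arXiv:1401.2479.

\bibitem[PV]{PV} F.~Paiano and B.~Velichkov, {\it Energy dissipation and free boundary stability of the Stefan problem,}
arXiv:2610.06267.

\bibitem[S]{S} P.~E.~Sacks, {\it Continuity of solutions of a singular parabolic equation,} Nonlinear Anal. 7 (1983),
387--409.

\bibitem[V]{V} J.~L.~V\'azquez, {\it The Porous Medium Equation: Mathematical Theory,} Oxford University Press, 2007.

\bibitem[Z]{Z} W.~P.~Ziemer, {\it Interior and boundary continuity of weak solutions of degenerate parabolic equations,}
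Trans. Amer. Math. Soc. 271 (1982), 733--748.

\end{thebibliography}
\end{document}
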